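\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{question}{Question}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}

\def\cbar{\overline{\mathbb C}}
\def\OO{\mathcal O}
\def\QQ{\mathcal Q}
\def\CC{\mathcal C}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\ov{\overline}
\def\sm{\setminus}
\def\eps{\varepsilon}
\def\St{\operatorname{St}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}

\title{Levy curves and the shrinking of pullbacks for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

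\begin{document}

\begin{abstract}
We prove that the only obstruction to uniform shrinking of pullbacks for a rational map is a sequence of slowly stretched curves. For a map $f$ of degree $d$, let $\theta_K(f)$ be the lower exponential growth rate of the least length of $f^n\circ\gamma$, where $\gamma$ is non-peripheral with respect to the critical points and their first $K$ images. Pullbacks of small disks centered on the Julia set shrink uniformly if and only if $\inf_K\theta_K(f)>0$. A single inequality $\theta_K(f)>10d/K$ already produces a puzzle, with no assumption on the Fatou set or on critical recurrence. The proof rests on a length--area estimate in the metrics pulled back by the iterates of $f$.
\end{abstract}

\subjclass[2020]{Primary 37F20; Secondary 37F10, 37F15}
\keywords{rational map, Levy cycle, puzzle, backward stability, local connectivity}
\maketitle

\section{Introduction}

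Let $f$ be a rational map of degree $d\ge2$ with Julia set $J_f$. A {\bf pullback} of a connected set $A$ at time $k$ is a component of $f^{-k}(A)$. We call $f$ {\bf shrinking} if, for some $r>0$, the pullbacks at time $k$ of the disks of radius $r$ centered on $J_f$ have diameters tending to $0$ uniformly as $k\to\infty$. This is a uniform version of backward stability \cite{Le}.

Post-critically finite maps are shrinking. This fact underlies the invariant curves of Bonk and Meyer \cite{BM}, as well as the invariant graphs and the cluster-Sierpi\'nski decomposition of Cui, Gao and Zeng \cite{CGZ}. When the critical orbits are infinite and recurrent, deciding whether pullbacks shrink is a basic difficulty in the study of Julia sets. For polynomials, there is the theorem of Yoccoz \cite{Hu} and its extension to all degrees.

\begin{theoremA}[{\cite[Theorem 1.1]{KvS}}]
Let $f$ be a finitely renormalizable polynomial without indifferent cycles. Then every point of $J_f$ lies in arbitrarily small puzzle pieces. The set $J_f$ is locally connected if it is connected, and it carries no invariant line field.
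\end{theoremA}

The puzzle in Theorem A is made of rays and equipotentials. A rational map need not have rays that separate anything, and it may have no Fatou set at all. Moreover, the absence of renormalizations and indifferent cycles does not imply shrinking for rational maps; see Remark \ref{rem:main}\,(2). There must be a further obstruction. For post-critically finite branched coverings, the obstruction to expansion is known to be a Levy cycle, that is, an essential curve that the dynamics does not stretch.

\begin{theoremB}[\cite{BD}]
A Thurston map that is not doubly covered by a torus endomorphism is combinatorially equivalent to an expanding map if and only if it has no Levy cycle.
\end{theoremB}

We show that, for an arbitrary rational map, the obstruction is again given by curves.

Fix a finite union $T$ of disjoint closed Jordan disks in the attracting basins of $f$ such that $f(T)\subset\operatorname{int}T$ and $\operatorname{int}T$ contains every attracting cycle and every critical point attracted by one. If there is no attracting cycle, then $T=\emptyset$. Put
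$$
\OO=\cbar\sm T,\qquad \OO_n=f^{-n}(\OO),\qquad \Lambda=\bigcap_{n\ge0}\OO_n .
$$
Then $\ov{\OO_{n+1}}\subset\OO_n$, and $\Lambda\supset J_f$ is the complement of the attracting basins. For $K\ge2$, let
$$
P_K=\{f^j(c): c\in\Lambda\text{ is critical},\ 0\le j\le K\}.
$$

\begin{definition}
A connected set $E\subset\OO$ is {\bf $K$-peripheral} if some component of $\cbar\sm E$ contains $T$ and all points of $P_K$ with at most one exception. Let $s_n(K)$ be the infimum of the spherical length of $f^n\circ\gamma$ over all curves $\gamma\subset\OO_n$, closed or not, that are not $K$-peripheral. The {\bf Levy exponents} of $f$ are
$$
\theta_K(f)=\liminf_{n\to\infty}\frac1n\log s_n(K),\qquad \theta(f)=\inf_{K\ge2}\theta_K(f).
$$
\end{definition}

Our main theorem is the following.

\begin{theorem}[Levy criterion]\label{thm:main}
A rational map $f$ is shrinking if and only if $\theta(f)>0$.
\end{theorem}

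By a {\bf renormalization} of $f$ we mean a polynomial-like restriction of an iterate, of degree at least two, whose filled Julia set $X$ is connected and contained in $\Lambda$. Its {\bf period} is the least $m\ge1$ with $f^m(X)=X$. In the absence of renormalizations of large period, one marked set suffices.

\begin{theorem}[One marked set]\label{thm:one}
Suppose that $\theta_K(f)>10d/K$ for some $K\ge2$, and that $f$ has no renormalization of period greater than $K$. Then $f$ is shrinking.
\end{theorem}

The remaining conclusions of Theorem A follow.

\begin{corollary}\label{cor:main}
Suppose that $\theta(f)>0$, or that $f$ satisfies the assumptions of Theorem \ref{thm:one}. Then $J_f$ is locally connected if it is connected, and $J_f$ carries no invariant line field unless $f$ is a flexible Latt\`es map.
\end{corollary}

\begin{remark}\label{rem:main}{\rm
(1) The assumption in Theorem \ref{thm:one} involves a single finite set and gives no direct bound on any diameter. A peripheral curve can be very long and pass close to every point of the sphere. The theorem says that a long continuum which is never expanded cannot hide among the marked points.

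(2) Some assumption beyond those of Theorem A is needed. Let $f(z)=e^{2\pi it}z^2(z-3)/(1-3z)$, with $t$ chosen so that the rotation number on the unit circle is irrational. The only critical point in $\Lambda$ is $1$, and every orbit on the circle is dense in it \cite{Yo}. It follows that $f$ has neither a renormalization nor an indifferent cycle. But the circle separates $T$ and is mapped homeomorphically onto itself. Thus $\theta_K(f)\le0$, and $f$ is not shrinking.

(3) The scale $1/K$ is the natural one. If a quadratic polynomial has a renormalization of period $m\ge2$, then the boundaries of the nested polynomial-like domains show that $\theta_m\le(\log2)/m$.

(4) In \cite{CGZ}, a core entropy of a post-critically finite map is proposed by minimizing entropy over invariant graphs. The number $\theta(f)$ is a lower counterpart of this quantity. It minimizes growth over single essential curves, and it makes sense for every rational map.}
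\end{remark}

The proof has three ingredients. The first is the main one. It builds a sequence of covers that plays the role of a puzzle. If $Q$ belongs to a family $\QQ_k$ of sets, its {\bf star} $\St(Q)$ is the union of all members of $\QQ_k$ that meet $Q$.

\begin{theorem}[Puzzle covers]\label{thm:cover}
Suppose that $\theta_K(f)>10d/K$ for some $K\ge2$. Then there are an integer $n\ge1$ and a finite cover $\QQ_0$ of $\ov{\OO_{n+1}}$ by domains in $\OO$ with the following properties, where $\QQ_k$ denotes the family of pullbacks at time $k$ of the members of $\QQ_0$.
\begin{enumerate}
\item Every member of $\QQ_k$ is simply connected and contains at most one point of $P_K$.
\item If $k\ge0$, $t\ge n$ and $Q\in\QQ_{k+t}$, then $\ov{\St(Q)}$ lies in a member of $\QQ_k$.
\item If $K'\ge K$ and $\theta_{K'}(f)>10d/K$, then for all large $k$, every member of $\QQ_k$ contains at most one point of $P_{K'}$.
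\end{enumerate}
\end{theorem}

The idea is as follows. Consider a ball of radius $R$ in the metric pulled back by $f^n$. If it is peripheral, then its pullbacks meet critical points at most once in $K$ steps each, so their degrees grow slowly. Because $f$ is conformal, the Cauchy--Schwarz inequality lets us cross the ball by a path of spherical length about $\sqrt R$. This gain of a square root outweighs the loss from the degree, so pullbacks of balls are smaller balls. Theorem \ref{thm:cover} is proved in Section \ref{sec:metrics}.

The second ingredient identifies what the covers fail to separate. For $x\in\Lambda$, let $S_k(x)$ be the union of the members of $\QQ_k$ containing $x$, and call $Y(x)=\bigcap_{k}S_k(x)$ the {\bf fiber} of $x$.

\begin{theorem}[Fibers]\label{thm:fiber}
In the setting of Theorem \ref{thm:cover}, the fibers partition $\Lambda$, and $f$ maps fibers onto fibers.
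\begin{enumerate}
\item A fiber of period $m$ is either a repelling periodic point or the filled Julia set of a renormalization. In the second case, some fiber in its cycle contains a critical point $c$ together with $f^m(c)$, and $m>K$.
\item If all periodic fibers are points, then all fibers are points, and the largest diameter of a member of $\QQ_k$ tends to $0$.
\end{enumerate}
\end{theorem}

Statement (1) is proved in Section \ref{sec:fibers}. Statement (2) is proved in Section \ref{sec:nice} by reduction to the Kozlovski--van Strien theorem on box mappings.

The third ingredient is the converse, proved in Section \ref{sec:consequences} together with Corollary \ref{cor:main}.

\begin{proposition}\label{prop:converse}
If $f$ is shrinking, then $\Lambda=J_f$ and $\theta(f)>0$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:one}]
Under the assumptions of Theorem \ref{thm:one}, all periodic fibers are points by Theorem \ref{thm:fiber}\,(1). Choose $r>0$ such that each disk of radius $r$ centered on $J_f$ lies in a member of $\QQ_0$. Its pullbacks at time $k$ lie in members of $\QQ_k$. So $f$ is shrinking by Theorem \ref{thm:fiber}\,(2).

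Now suppose that $\theta(f)>0$, and choose $K\ge2$ with $\theta(f)>10d/K$. Assume that some fiber of period $m$ is not a point. Then some fiber contains a critical point $c$ and $f^m(c)$. These two points lie in a common member of $\QQ_k$ for every $k$. They are distinct, since a periodic critical point does not belong to $\Lambda$. This contradicts Theorem \ref{thm:cover}\,(3) with $K'=m$. Hence all periodic fibers are points, and $f$ is shrinking as before. The converse is Proposition \ref{prop:converse}.
\end{proof}

Distances, diameters and areas are spherical unless another metric is named.

\subsection{Related work}
Beyond polynomials, puzzles have been built in families where the Fatou set provides the cuts. Examples are Newton maps \cite{DS,RYZ} and, recently, certain maps with disconnected Julia sets \cite{GGP,Ze}. Rees \cite{Re} constructed Markov partitions that persist near geometrically finite maps whose Fatou components have disjoint closed disks as closures. Rivera-Letelier \cite{RL} introduced nice couples and constructed them under a backward contraction assumption; see \cite{RLS} for consequences concerning rigidity. These works assume a special configuration of Fatou components, closeness to a known map, or a metric condition along the critical orbits. As far as we know, no criterion of Levy type was available for maps with arbitrary critical recurrence.

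Several ideas below come from earlier work. Measuring expansion by the cost of joining marked sets goes back to the combinatorial expansion factor of \cite{BM}. Covers generated by pullback are the basic objects of \cite{HP}, and property (2) of Theorem \ref{thm:cover} is the star-refinement property from metrization theory. For post-critically finite maps, collapsing what is not expanded is the approach of \cite{DHS}, and it is closely related to the decomposition in \cite{CGZ}. The construction in Section \ref{sec:nice} adapts that of \cite{RL}. The a priori bounds needed for persistently recurrent critical points are those of \cite{KSS,KL,KvS}; we use them only through Theorem \ref{thm:box}. The new step is the contraction estimate of Section \ref{sec:metrics}.

\subsection{Future directions}
Theorem \ref{thm:main} is a criterion. It does not classify the maps that fail it, and we have not been able to do so. We expect that rotation is the only cause of failure besides infinite renormalization and indifferent cycles. Rotation sets of bounded type are studied in \cite{Li}.

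\begin{conjecture}
Let $f$ be a rational map without indifferent cycles whose renormalizations have bounded periods. If $\theta(f)\le0$, then $J_f$ contains a periodic non-degenerate continuum without periodic points.
\end{conjecture}

A first step would be to remove the quantitative threshold.

\begin{question}
If the renormalizations of $f$ have bounded periods and $\theta_K(f)>0$ for every $K$, must $\theta(f)$ be positive?
\end{question}

\section{Balls in the pulled-back metrics}\label{sec:metrics}

In this section we prove Theorem \ref{thm:cover}. Fix $K\ge2$ with $\theta_K(f)>10d/K$, and set
$$
D=4^{d-1},\qquad \eps=\frac{\log D}{K}.
$$
Since $7\log4<10$, we can fix $\theta$ with $7\eps<\theta<\theta_K(f)$. Points of $P_K$ are called {\bf marked}, and peripheral means $K$-peripheral. Constants denoted by $C$ depend only on $f$, $T$, $K$ and $\theta$.

We use three elementary facts.
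\begin{itemize}
\item[(F1)] Every critical point and critical value in $\OO$ is marked, and no critical point in $\OO$ is periodic.
\item[(F2)] The product of the local degrees of all critical points is at most $D$, because $e\le2^{e-1}$ for every integer $e\ge1$.
\item[(F3)] If $T=\emptyset$, then $f(P_{K-1})$ has at least three points. Indeed, it contains the critical values of $f^2$. If there were only two of these, they would form an invariant set, and $f$ would be conjugate to $z^{\pm d}$.
\end{itemize}

\subsection{Hulls}
Let $B$ be a peripheral domain. By (F3), only one component of $\cbar\sm B$ contains $T$ and all but at most one marked point. We call it the {\bf outer component} of $B$. Its complement $\wh B$ is the {\bf hull} of $B$.

\begin{lemma}\label{lem:hull}
Let $B$ and $B'$ be peripheral domains.
\begin{enumerate}
\item The hull $\wh B$ is a simply connected domain in $\OO$ containing at most one marked point, and $\partial\wh B\subset\partial B$. It is exhausted by Jordan disks whose boundaries lie in $B$.
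\item Every subdomain of $B$ is peripheral, and its hull lies in $\wh B$. If $B\cap B'=\emptyset$, then $\wh B$ and $\wh{B'}$ are disjoint or nested.
\item There is $\eta>0$ such that $\dist(\wh B,T)\ge\eta$ whenever $B\subset\OO_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ and $O'$ be the outer components of $B$ and $B'$.

(1) The set $O$ is a component of the compact set $\cbar\sm B$. Hence any continuum in $\wh B$ is separated from $O$ by a Jordan curve in $B$. The other assertions are immediate.

(2) The first assertion is clear. Suppose that $B\cap B'=\emptyset$, and note that $O\cap O'\ne\emptyset$. If $B'\not\subset O$, then $B'$ misses the connected set $O\cup B$. So $O\cup B\subset O'$, and $\wh{B'}\subset\wh B$. The case $B\not\subset O'$ is symmetric. If $B'\subset O$ and $B\subset O'$, then the connected set $\wh B$ misses $B'$ and meets $O'$, so it lies in $O'$.

(3) Choose $\eta$ so that $f$ maps the $\eta$-neighborhood of $T$ into $T$. This neighborhood misses $B$, and each of its components meets $T$. So it lies in $O$.
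\end{proof}

Let $\sigma$ be the spherical metric on $\OO$ divided by $\min\{1,\dist(z,T)\}$. It is complete and not smaller than the spherical metric, and its unit balls have uniformly bounded $\sigma$-area. For $x,y\in\OO_p$, let $d_p(x,y)$ be the infimum of the $\sigma$-length of $f^p\circ\gamma$ over the paths $\gamma\subset\OO_p$ from $x$ to $y$. On each component of $\OO_p$, this is a length metric that induces the usual topology and has compact closed balls. Write $B_p(x,R)$ for the open ball, and $\wh B_p(x,R)$ for its hull when it is peripheral.

\begin{lemma}\label{lem:ball}
There is a constant $C_K$ such that $B_p(x,R)$ is peripheral whenever $R\ge1$ and $C_KR<s_p(K)$.
\end{lemma}

\begin{proof}
Put $B=B_p(x,R)$. By an \emph{object} we mean a marked point or a component of $T$. For each object in $B$, choose a path in $B$ from $x$ to it of $d_p$-length less than $R$.

Suppose that two objects lie in different components of $\cbar\sm B$. Choose a piecewise smooth Jordan curve in $B$ separating them. Cut it into arcs of $d_p$-length at most $1$, and join the cut points to $x$ by paths in $B$ of $d_p$-length less than $R$. This writes the curve as a sum of loops based at $x$, each of $d_p$-length at most $2R+1$. By additivity of winding numbers, one of these loops separates the two objects. Choose such a loop for each such pair.

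The chosen paths and loops are traced by one curve $\gamma\subset B$ of $d_p$-length at most $C_KR$. Thus $\gamma$ is peripheral. So one component of $\cbar\sm\gamma$ contains all objects except possibly one marked point. By construction, the objects in this component are not in $B$, and they all lie in one component of $\cbar\sm B$.
\end{proof}

Since $\theta<\theta_K(f)$, we can fix $p_0\ge1$ such that $2D\le e^{\theta p_0}$ and
\begin{equation}\label{eq:peripheral}
B_p(x,R)\text{ is peripheral whenever }p\ge p_0\text{ and }R\le e^{\theta p}.
\end{equation}

\subsection{Degrees of pullbacks}

\begin{lemma}\label{lem:pullback}
Let $p\ge p_0$ and $2DR\le e^{\theta p}$. Let $Q$ be a pullback of $\wh B_p(x,R)$ at time $k$. Then $Q$ is simply connected, $\deg(f^k|_Q)\le De^{\eps k}$, and
$$
Q\subset\wh B_{p+k}\bigl(x',2De^{\eps k}R\bigr)\quad\text{for some }x'\in Q\cap f^{-k}(x).
$$
In particular, $Q$ contains at most one marked point.
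\end{lemma}

\begin{proof}
The ball in the conclusion is peripheral by \eqref{eq:peripheral}. We argue by induction on $k$; the case $k=0$ is clear. Put $Q_j=f^{k-j}(Q)$. By induction, each of $Q_0,\dots,Q_{k-1}$ is simply connected and contains at most one marked point.

By (F1), each of these domains contains at most one critical value. Hence $Q_k=Q$ is simply connected. Moreover, for $1\le j\le k$, the domain $Q_j$ contains at most one critical point, and $\deg(f|_{Q_j})$ is the local degree at that point, or $1$ if there is none.

Suppose that a critical point $c$ lies in both $Q_j$ and $Q_{j+m}$, where $1\le m\le K$. Then $Q_j$ contains the two distinct marked points $c$ and $f^m(c)$, which is impossible because $j<k$. So each critical point lies in at most $k/K+1$ of the domains $Q_1,\dots,Q_k$. By (F2),
$$
N:=\deg(f^k|_Q)\le D^{k/K+1}=De^{\eps k}.
$$

By Lemma \ref{lem:hull}\,(1), we can exhaust $Q_0$ by Jordan disks $\Omega$ that contain the critical values of $f^k|_Q$ and satisfy $\partial\Omega\subset B_p(x,R)$. Their preimages $\Omega'$ in $Q$ are Jordan disks exhausting $Q$. By lifting paths, we see that $\partial\Omega'$ is covered by the $d_{p+k}$-balls of radius $R$ around the points of $Q\cap f^{-k}(x)$. There are at most $N$ such points, and $\partial\Omega'$ is connected. Hence
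$$
\partial\Omega'\subset B':=B_{p+k}(x',2De^{\eps k}R)
$$
for one of these points $x'$. After passing to a subsequence, we may assume that $x'$ does not depend on $\Omega$.

The outer component of $B'$ lies on one side of $\partial\Omega'$. We claim that it is not in $\Omega'$. If $T\ne\emptyset$, this holds because $Q\cap T=\emptyset$. If $T=\emptyset$ and the claim failed, then $Q$ would contain all but at most one marked point. By (F3), $Q_{k-1}$ would then contain two marked points, a contradiction. Therefore $\Omega'\subset\wh{B'}$, and $Q\subset\wh{B'}$.
\end{proof}

\subsection{A length--area estimate}
The next lemma uses the conformality of $f$. It allows us to cross a ball of radius $R$ at a cost of about $\sqrt R$.

\begin{lemma}\label{lem:area}
Let $p\ge p_0$, $R\ge1$ and $R+1\le e^{\theta p}$. Then every point $y\in\wh B_p(x,R)$ is joined to $x$ by a path in $\wh B_p(x,R+1)$ of $\sigma$-length at most $C\sqrt{Re^{\eps p}}$.
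\end{lemma}

\begin{proof}
Put $B=B_p(x,R)$ and $B^+=B_p(x,R+1)$. By Lemma \ref{lem:hull}\,(3), $\sigma$ is comparable to the spherical metric on $\wh{B^+}$. So it suffices to bound the spherical length. A great-circle arc from a point of $\wh B\sm B$ to $x$ meets $B$ before it leaves $\wh B$. Hence we may assume that $y\in B$.

Let $g$ be the density of $(f^p)^*\sigma$ with respect to the spherical metric, and let $dA$ be spherical area. We claim that
\begin{equation}\label{eq:unit}
\int_{B_p(z,1)}g^2\,dA\le Ce^{\eps p}\qquad\text{for all }z\in\OO_p .
\end{equation}
Indeed, $B_p(z,1)$ lies in a pullback of $\wh B_{p_0}(f^{p-p_0}(z),1)$ at time $p-p_0$. By Lemma \ref{lem:pullback}, $f^p$ takes each value at most $d^{p_0}De^{\eps p}$ times on $B_p(z,1)$. Its image lies in a unit ball of $\sigma$. This proves \eqref{eq:unit}.

Choose a path $\gamma$ from $x$ to $y$ of $d_p$-length less than $R$. Put $u=d_p(\cdot,\gamma)$ and $U_t=\{u<t\}$. The set $U_{1/2}$ is covered by at most $2R+1$ unit balls of $d_p$. The function $u$ is locally Lipschitz, and $|\nabla u|\le g$ almost everywhere. By the coarea formula, the Cauchy--Schwarz inequality and \eqref{eq:unit},
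$$
\int_0^{1/2}\mathcal H^1(\{u=t\})\,dt\le\int_{U_{1/2}}g\,dA\le C\Bigl(\int_{U_{1/2}}g^2\,dA\Bigr)^{1/2}\le C\sqrt{Re^{\eps p}} .
$$
Choose $t\in(0,1/2)$ with $\mathcal H^1(\{u=t\})\le C\sqrt{Re^{\eps p}}$.

The domain $U_t$ is compactly contained in $B^+$, so it is peripheral. The boundary $\Gamma$ of its hull is a continuum contained in $\{u=t\}$, and $\wh{U_t}\cup\Gamma\subset\wh{B^+}$. Since $\Gamma$ has finite length, any two of its points are joined by an arc in $\Gamma$ of length at most $\mathcal H^1(\Gamma)$. Finally, $x$ and $y$ are joined to $\Gamma$ by great-circle arcs in $\wh{U_t}\cup\Gamma$. These three arcs form the required path.
\end{proof}

\begin{proposition}[Contraction]\label{prop:contraction}
Let $n$ be sufficiently large, and put $R=e^{6\eps n}$. For every $x\in\OO_n$ and $n\le t\le2n$, each pullback $Q$ of $\wh B_n(x,4R)$ at time $t$ lies in a ball $B_n(x',R/2)$ with $x'\in\OO_{n+1}$.
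\end{proposition}

\begin{proof}
Put $R_1=8De^{7\eps n}$. Since $\theta>7\eps$, we have $2D(R_1+1)\le e^{\theta n}$ for large $n$. Hence Lemmas \ref{lem:pullback} and \ref{lem:area} apply to all the balls below.

The domain $f^n(Q)$ is a pullback of $\wh B_n(x,4R)$ at time $t-n\le n$. By Lemma \ref{lem:pullback}, it lies in $\wh B_t(x_1,R_1)$ for some $x_1\in\OO_t$. By Lemma \ref{lem:area}, each of its points is joined to $x_1$ by a path in $\wh B_t(x_1,R_1+1)$ of $\sigma$-length less than
$$
L=C\sqrt{R_1e^{2\eps n}}=C'e^{9\eps n/2}.
$$

Let $Q^+$ be the pullback of $\wh B_t(x_1,R_1+1)$ at time $n$ that contains $Q$. By Lemma \ref{lem:pullback}, $Q^+$ contains at most $De^{\eps n}$ points of $f^{-n}(x_1)$. The paths above lift under $f^n$ to paths in $Q^+\subset\OO_n$ of $d_n$-length less than $L$. So $Q$ is covered by the $d_n$-balls of radius $L$ around these points. Since $Q$ is connected, it lies in the ball around one of them of radius
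$$
2De^{\eps n}L=2DC'e^{11\eps n/2}.
$$
This radius is at most $R/2$ for large $n$. The center belongs to $f^{-n}(\OO_t)\subset\OO_{n+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cover}}
Fix $n$ and $R$ as in Proposition \ref{prop:contraction}. Cover the compact set $\ov{\OO_{n+1}}\subset\OO_n$ by finitely many balls $B_n(x_i,R/2)$. Let $\QQ_0$ consist of those hulls $\wh B_n(x_i,R)$ that are maximal under inclusion. Then every ball $B_n(x',R/2)$ with $x'\in\OO_{n+1}$ lies in a member of $\QQ_0$. Statement (1) follows from Lemma \ref{lem:pullback}.

If two distinct members of $\QQ_0$ meet, then the corresponding balls meet, by Lemma \ref{lem:hull}\,(2) and maximality. Hence the star of $\wh B_n(x_i,R)$ lies in $\wh B_n(x_i,3R)$, and its closure lies in $\wh B_n(x_i,4R)$.

Let $Q\in\QQ_{k+t}$ with $n\le t\le2n$. Then $f^{k+t}$ maps the connected set $\ov{\St(Q)}$ into some $\wh B_n(x_i,4R)$. By Proposition \ref{prop:contraction}, $f^k(\ov{\St(Q)})$ lies in a member of $\QQ_0$. So $\ov{\St(Q)}$ lies in a member of $\QQ_k$. Every integer $t\ge n$ is a sum of integers in $[n,2n]$, and statement (2) follows.

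Finally, by Lemma \ref{lem:pullback}, each member of $\QQ_k$ lies in the hull of a $d_{n+k}$-ball $B$ of radius $2De^{\eps k}R$. If $K'\ge K$ and $\theta_{K'}(f)>10d/K>\eps$, then $B$ is $K'$-peripheral for all large $k$, by Lemma \ref{lem:ball} applied to $K'$. Its outer components with respect to $P_K$ and $P_{K'}$ coincide. So $\wh B$ contains at most one point of $P_{K'}$. This proves statement (3). \qed

\section{Fibers and renormalization}\label{sec:fibers}

In this section and the next, $n$ and $\QQ_k$ are as in Theorem \ref{thm:cover}. Each $\QQ_k$ is a finite cover of $\Lambda$ by domains in $\OO_k$. We refer to Theorem \ref{thm:cover}\,(2) as the {\bf star property}.

\begin{lemma}\label{lem:fiber}
Let $x\in\Lambda$.
\begin{enumerate}
\item The fiber $Y(x)$ is a point or a non-separating continuum in $\Lambda$. It contains at most one point of $P_K$. Every neighborhood of $Y(x)$ contains $S_k(x)$ for all large $k$.
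\item The fibers partition $\Lambda$. A set that lies in a member of $\QQ_k$ for infinitely many $k$ lies in one fiber.
\item The fiber $Y(x)$ is a component of $f^{-1}(Y(f(x)))$. In particular, $f(Y(x))=Y(f(x))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the star property, for each $k\ge0$ and $t\ge n$ there is $Q\in\QQ_k$ with
\begin{equation}\label{eq:nest}
\ov{S_{k+t}(x)}\subset Q\subset S_k(x).
\end{equation}
So $Y(x)$ is the intersection of a sequence of simply connected domains, each compactly contained in the preceding one. This gives (1).

We have $y\in Y(x)$ exactly when $x$ and $y$ lie in a common member of $\QQ_k$ for every $k$. By the star property, this is an equivalence relation, and it suffices to check the condition for infinitely many $k$. This gives (2).

Clearly $f(Y(x))\subset Y(f(x))$. Conversely, $Y(f(x))$ lies in a member of $\QQ_k$ for every $k$. So the component of its preimage through $x$ lies in a member of $\QQ_{k+1}$ for every $k$, and hence in $Y(x)$. This gives (3).
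\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fiber}\,(1)]
Let $Y=Y(x)$ have period $m$, and fix a multiple $M\ge2n$ of $m$. By \eqref{eq:nest}, there is $U\in\QQ_k$ containing $\ov{S_{k+n}(x)}$. Take $k$ so large that $U\sm Y$ contains no critical value of $f^M$.

Let $U'$ be the pullback of $U$ at time $M$ that contains $Y$. Then $U'\subset S_{k+M}(x)\subset S_{k+n}(x)$, so $U'\Subset U$. The successive pullbacks of $U$ under $f^M$ that contain $Y$ are nested and belong to $\QQ_{k+iM}$, $i\ge0$. Hence their intersection is $Y$.

If $f^M:U'\to U$ has degree one, then $Y$ is a repelling periodic point by the Schwarz lemma. Otherwise, this map is polynomial-like, and all its critical values lie in $Y$. Then the preimage of $Y$ in $U'$ is connected, so it equals $Y$. The same holds for the iterates of this map, and therefore its filled Julia set is $Y$.

In the second case, some fiber in the cycle of $Y$ contains a critical point $c$ of $f$. That fiber also contains $f^m(c)\ne c$. Since it contains at most one point of $P_K$, we get $m>K$.
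\end{proof}

\section{Nice couples and the triviality of fibers}\label{sec:nice}

Throughout this section, we assume that all periodic fibers are points. Then no fiber containing a critical point is periodic.

Let $\CC$ be the set of critical points $c\in\Lambda$ such that $f^j(Y(c))$ contains no critical point for any $j\ge1$. There is an integer $j_0\ge0$ such that the fiber of each critical point in $\Lambda$ is mapped onto some $Y(c)$, $c\in\CC$, in at most $j_0$ steps.

Each member of $\QQ_k$ contains at most one critical point and at most one critical value. Consequently, all pullbacks of its simply connected subdomains are simply connected.

\subsection{Nice couples}

\begin{lemma}\label{lem:nice}
There are an integer $l$ and, for each $c\in\CC$, a simply connected domain $V_c$, a compact set $E_c$ and a domain $A_c\in\QQ_l$ with the following properties.
\begin{enumerate}
\item $Y(c)\subset V_c\subset E_c\subset A_c$, and the domains $A_c$ are pairwise disjoint.
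\item Every fiber that meets $V_c$ lies in $E_c$.
\item For $c,c'\in\CC$, every pullback of $A_{c'}$ at a positive time is contained in $V_c$ or disjoint from it.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fiber}, we can choose $k$ so large that the sets $S_k(c)$, $c\in\CC$, are pairwise disjoint and
\begin{equation}\label{eq:return}
f^t(S_k(c))\cap S_k(c')=\emptyset\qquad\text{for }c,c'\in\CC,\ 1\le t\le4n .
\end{equation}
Choose $A_c^3\in\QQ_{k+3n}$ containing $Y(c)$. For $i=2,1,0$ in turn, choose $A_c^i\in\QQ_{k+in}$ containing $\ov{\St(A^{i+1}_c)}$. Then $A_c^0\subset S_k(c)$. Write $A^i=\bigcup_{c\in\CC}A^i_c$.

Let $U$ be a pullback of some $A^0_{c'}$ at a time $t\ge1$, and suppose that $U$ meets $A^0_c$. Then $t>4n$ by \eqref{eq:return}. So $U$ lies in a member of $\QQ_{k+n}$ and in a member of $\QQ_{k+3n}$. Therefore
\begin{equation}\label{eq:absorb}
U\cap A^i_c\ne\emptyset\ \Longrightarrow\ U\subset A^{i-1}_c\qquad(i=1,3).
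\end{equation}

Put $G_N=\bigcup_{t=0}^Nf^{-t}(A^1)$. We claim that each component of $G_N$ lies in a pullback of some $A^0_c$ at a time $t\ge0$. This is clear for $N=0$. If it holds for $N$, then each component of $f^{-1}(G_N)$ lies in such a pullback with $t\ge1$. By \eqref{eq:absorb}, those components that meet $A^1_c$ lie in $A^0_c$. Since $G_{N+1}=A^1\cup f^{-1}(G_N)$, the claim holds for $N+1$.

Let $G=\bigcup_NG_N$, and let $V_c'$ be the component of $A^3\cup f^{-1}(G)$ containing $A_c^3$. By the claim and \eqref{eq:absorb}, every component of $f^{-1}(G_N)$ that meets $A^3_c$ lies in $A_c^2$. Letting $N\to\infty$, we obtain $V'_c\subset A_c^2$.

Let $V_c$ be the union of $V_c'$ and all components of $\cbar\sm V_c'$ other than the one containing $\cbar\sm A_c^2$. Then $V_c\subset A^2_c$ is a simply connected domain. Set
$$
A_c=A^1_c,\qquad E_c=\ov{\St(A_c^2)},\qquad l=k+n.
$$
Statements (1) and (2) are clear. A pullback of $A_{c'}$ at a positive time is a connected subset of $f^{-1}(G)$. So it lies either in $V_c'$ or in one component of $\cbar\sm V_c'$. This gives (3).
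\end{proof}

Put $V=\bigcup_{c\in\CC}V_c$. Suppose that $z\in V$ first returns to $V$ at time $t\ge1$, and that $f^t(z)\in V_c$. Let $W\subset U$ be the pullbacks of $V_c$ and $A_c$ at time $t$ that contain $z$. We call $W$ a {\bf return domain} and $U$ its {\bf extension}.

\begin{lemma}\label{lem:return}
With this notation, the following statements hold.
\begin{enumerate}
\item $U\subset V$, and $f^i(U)\cap V=\emptyset$ for $0<i<t$. Distinct return domains are disjoint.
\item $\deg(f^t|_U)\le D_1:=d^{j_0+1}$.
\item If the orbit of $x$ first enters $W$ at time $s\ge0$, then $f^s$ has degree at most $D$ on the pullback of $W$ at time $s$ that contains $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first two assertions follow from Lemma \ref{lem:nice}\,(3). Thus all points of $W$ have the same first return time, and $W$ is determined by any one of them.

(2) Suppose that $0<i<t$ and $f^i(U)$ contains a critical point. This point belongs to $\Lambda$, so $f^{i+j}(U)$ meets $V$ for some $j\le j_0$. By (1), $i\ge t-j_0$. Hence at most $j_0+1$ of the $t$ steps have degree greater than one.

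(3) We first show that a pullback $X$ of $W$ at a time $m\ge1$ that meets $W$ lies in $W$. Indeed, $f^t(X)$ is a pullback of $V_c$ at time $m$, and it meets $V_c$. By Lemma \ref{lem:nice}\,(3), it lies in $V_c$. Hence $X\subset W$.

Now let $X_i$, $0\le i\le s$, be the pullback of $W$ at time $s-i$ that contains $f^i(x)$. Suppose that $X_i\cap X_j\ne\emptyset$ with $i<j$. Then $X_{s-j+i}$ meets $W$, so it lies in $W$. This contradicts the choice of $s$. Thus the domains $X_i$ are pairwise disjoint, and the degree is at most $D$ by (F2).
\end{proof}

\subsection{Conical points and box mappings}
We call $x\in\Lambda$ {\bf conical} if there are a domain $A\in\QQ_k$ for some $k$, a compact set $E\subset A$, and an integer $N$ such that the following holds for infinitely many $t$: the fiber $Y(f^t(x))$ lies in $E$, and $f^t$ has degree at most $N$ on the pullback of $A$ at time $t$ that contains $x$.

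\begin{lemma}\label{lem:conical}
The fiber of a conical point is a point.
\end{lemma}

\begin{proof}
We may assume that $E$ is a closed Jordan disk. Let $A_t$ and $E_t$ be the pullbacks of $A$ and $E$ at time $t$ that contain $x$. For the times $t$ in the definition, $Y(x)\subset E_t$, and the annulus $A_t\sm E_t$ has modulus at least $\operatorname{mod}(A\sm E)/N$. On the other hand, $A_t\subset S_{k+t}(x)$ lies in arbitrarily small neighborhoods of $Y(x)$. If $Y(x)$ were not a point, these moduli would tend to $0$.
\end{proof}

Finite box mappings and their filled Julia sets $K(\Phi)$ are defined in Appendix \ref{app}.

\begin{proposition}\label{prop:cases}
There is a countable collection of finite box mappings $\Phi$, each given on every component of its domain by an iterate of $f$ and each satisfying the assumptions of Theorem \ref{thm:box}, with the following property. Every $x\in\Lambda$ either is conical or has an iterate whose entire fiber lies in some $K(\Phi)$.
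\end{proposition}

\begin{proof}
We distinguish three cases.

\smallskip
\emph{Case 1. The orbit of $x$ visits $V$ finitely many times.}

Then there is $i_0$ such that $f^i(x)$ lies outside the open set $H=\bigcup_{j\le j_0}f^{-j}(V)$ for all $i\ge i_0$. The set $H$ contains the fiber of every critical point $e\in\Lambda$. Choose $k$ with $S_k(e)\subset H$ for all such $e$.

For each $t>i_0$, choose $A\in\QQ_{k+n}$ containing $E=\ov{S_{k+2n}(f^t(x))}$. Only finitely many pairs $(A,E)$ occur. For $i_0\le i\le t$, the pullback of $A$ at time $t-i$ that contains $f^i(x)$ lies in a member of $\QQ_k$. This member contains no critical point $e$, for otherwise $f^i(x)\in S_k(e)\subset H$. Hence $x$ is conical with $N=d^{i_0}$.

\smallskip
\emph{Case 2. The orbit of $x$ visits infinitely many return domains.}

Let $W$ be one of them. Let $t_1$ be the time of the first entry into $W$, and let $t_2<t_3$ be the times of the next two visits to $V$, with $f^{t_2}(x)\in V_{c'}$ and $f^{t_3}(x)\in V_c$.

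By Lemma \ref{lem:return}, the pullback of $A_c$ along the orbit from time $t_3$ to time $t_2$ has degree at most $D_1$ and lies in $V_{c'}$. The pullback of $V_{c'}$ along the orbit from time $t_2$ to time $0$ has degree at most $DD_1$. Moreover, $Y(f^{t_3}(x))\subset E_c$. Different domains $W$ give different times $t_1$. Hence $x$ is conical with $N=DD_1^2$.

\smallskip
\emph{Case 3. The orbit of $x$ visits $V$ infinitely often, but only in the return domains $W_1,\dots,W_q$.}

Write $f^{t_i}:W_i\to V_{c(i)}$ for the return maps and $U_i$ for the extensions. The set $Z_i=U_i\cap f^{-t_i}(E_{c(i)})$ is a compact subset of $V$, and it contains $W_i$. For each $c\in\CC$, choose a smooth Jordan disk $\wt V_c\Subset V_c$ that contains $V_c\cap\bigcup_iZ_i$ and all critical values in $V_c$ of these $q$ return maps. Then
$$
\wt W_i=W_i\cap f^{-t_i}(\wt V_{c(i)})
$$
is a Jordan disk compactly contained in $W_i$. So the maps $f^{t_i}:\wt W_i\to\wt V_{c(i)}$ form a finite box mapping $\Phi$. We fix one such $\Phi$ for each finite set of return domains, which gives a countable collection.

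If an iterate $y$ of $x$ lies in $W_i$, then $Y(y)\subset Z_i$ by Lemma \ref{lem:nice}\,(2). The same holds at the next visit, so $f^{t_i}(Y(y))\subset\wt V_{c(i)}$. Since $Y(y)$ is connected, it lies in $\wt W_i$. Therefore $Y(y)\subset K(\Phi)$.

It remains to verify the assumptions of Theorem \ref{thm:box}. A puzzle piece of $\Phi$ of depth $j$ lies in a member of $\QQ_{l+t}$ for some $t\ge j$. By Lemma \ref{lem:fiber}\,(2), every connected subset of $K(\Phi)$ lies in one fiber. If this subset is periodic under $\Phi$, then the fiber is periodic, so it is a repelling periodic point. Hence all periodic points of $\Phi$ are repelling, and no iterate of $\Phi$ has a polynomial-like restriction with connected filled Julia set.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fiber}\,(2)}
Let $x\in\Lambda$. If $x$ is conical, then $Y(x)$ is a point by Lemma \ref{lem:conical}. Otherwise, $Y(y)\subset K(\Phi)$ for an iterate $y$ of $x$ and a box mapping $\Phi$ from Proposition \ref{prop:cases}. Being connected, $Y(y)$ lies in every puzzle piece of $\Phi$ that contains $y$. By Theorem \ref{thm:box}, it is a point. So is $Y(x)$, by Lemma \ref{lem:fiber}\,(3).

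Suppose that the diameters do not tend to $0$. Then, along a subsequence, there are $Q_k\in\QQ_k$ and $x_k,y_k\in Q_k$ with $x_k\to x$, $y_k\to y$ and $x\ne y$. Fix $j$. Since $\QQ_{j+n}$ is finite, one of its members contains infinitely many of the $Q_k$. By the star property, $x$ and $y$ lie in a common member of $\QQ_j$. As $j$ is arbitrary, they lie in one fiber, a contradiction. \qed

\section{Consequences of shrinking}\label{sec:consequences}

\subsection{Proof of Proposition \ref{prop:converse}}
Let $r$ be as in the definition of a shrinking map. A disk centered at a parabolic point contains a petal, and so do its pullbacks along the parabolic cycle at all multiples of some fixed time. A disk centered on the boundary of a rotation domain contains a small disk in that domain, whose pullbacks within the cycle of the domain do not shrink. Hence $f$ has neither parabolic points nor rotation domains. By Sullivan's theorem and the classification of periodic Fatou components, $\Lambda=J_f$.

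Choose $j\ge1$ such that $\OO_j$ lies in the $r/2$-neighborhood of $J_f$. For each $\eta>0$ there is an integer $p(\eta)\ge1$ with the following property:
\begin{equation}\label{eq:expand}
t\ge p(\eta),\quad \gamma\subset\OO_{t+j},\quad \diam\gamma\ge\eta\ \Longrightarrow\ \diam f^t(\gamma)\ge r/2
\end{equation}
for every curve $\gamma$. Indeed, otherwise $f^t(\gamma)$ lies in a disk of radius $r$ centered on $J_f$, and $\gamma$ lies in one of its pullbacks. Put $p=p(r/4)$.

Fix $K$. There is $\eta_K>0$ such that every curve in $\OO_1$ of diameter less than $\eta_K$ is $K$-peripheral. Let $N$ be large, and let $\gamma\subset\OO_N$ be a curve that is not $K$-peripheral. By \eqref{eq:expand}, its image under $f^{p(\eta_K)}$ has diameter at least $r/2$.

A curve of diameter at least $r/2$ contains two non-overlapping subcurves of diameter at least $r/4$. So every further $p$ steps double the number of non-overlapping subcurves of diameter at least $r/2$, as long as the time does not exceed $N-j$. The remaining steps, of which there are at most $j+p$, send each such subcurve to a curve of length at least a constant $a>0$, because no iterate of $f$ is constant on a continuum. Therefore
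$$
s_N(K)\ge a\,2^{(N-j-p(\eta_K))/p-1}.
$$
Thus $\theta_K(f)\ge(\log2)/p$ for every $K$. \qed

\subsection{Proof of Corollary \ref{cor:main}}
In both cases $f$ is shrinking, $\Lambda=J_f$, and the results of Sections \ref{sec:metrics}--\ref{sec:nice} apply.

\smallskip
\emph{Line fields.} Suppose that $J_f$ carries an invariant line field. By Theorem \ref{thm:box}, its support meets each of the countably many sets $K(\Phi)$ from Proposition \ref{prop:cases} in a null set. The same holds for their iterated preimages. So almost every point of the support is conical, and $f$ is a flexible Latt\`es map by Theorem \ref{thm:conical}.

\smallskip
\emph{Local connectivity.} Suppose that $J_f$ is connected and $J_f\ne\cbar$. Induction and the star property give the following two statements.
\begin{itemize}
\item[(a)] A connected union of $M$ members of $\QQ_k$ lies in a member of $\QQ_{k-Mn}$, provided that $k\ge Mn$.
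\item[(b)] If $Q_i\in\QQ_{k+in}$ for $1\le i\le N$ and consecutive $Q_i$ meet, then $Q_1\cup\dots\cup Q_N$ lies in a member of $\QQ_k$.
\end{itemize}
By (a), for each compact family of paths in $\ov{\OO_{n+1}}$ there is $M$ such that every lift of one of these paths under $f^k$, $k\ge Mn$, lies in a member of $\QQ_{k-Mn}$.

Let $U$ be a Fatou domain of period $p$. It is simply connected, and $f^p|_U$ is conformally conjugate to a Blaschke product that is expanding on the unit circle. Choose a closed curve $\gamma_0\subset U$ corresponding to a circle close to the unit circle. Let $\gamma_i\subset U$ be its successive lifts under $f^p$, and choose a homotopy from $\gamma_0$ to $\gamma_1$ in a collar of $\partial U$ contained in $\OO_{n+1}$. Lift it to homotopies from $\gamma_i$ to $\gamma_{i+1}$. For large $i$, each track of the $i$-th homotopy lies in a member of $\QQ_{ip-Mn}$.

Group the tracks into blocks of $n$, and apply (a), (b) and Theorem \ref{thm:fiber}\,(2). It follows that the curves $\gamma_i$ converge uniformly. Their limit parametrizes $\partial U$, so $\partial U$ is locally connected. By pullback, every Fatou domain has a locally connected boundary.

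All but finitely many Fatou domains lie in $\OO_{n+1}$. Those that do are univalent pullbacks of finitely many Fatou domains $U'\subset\OO_{n+1}$. The images of the radii under a Riemann map of $U'$ form a compact family of paths in $\ov{\OO_{n+1}}$. Hence a pullback of $U'$ at a large time $k$ is covered by members of $\QQ_{k-Mn}$ that have a point in common. So the diameters of the Fatou domains tend to $0$. By \cite[Lemma 19.5]{Mi}, $J_f$ is locally connected. \qed

\appendix
\section{Two results from the literature}\label{app}

A {\bf finite box mapping} is a holomorphic map $\Phi:\mathcal U\to\mathcal V$, where $\mathcal U\Subset\mathcal V$ are each a union of finitely many Jordan disks with disjoint closures, and $\Phi$ maps each component of $\mathcal U$ properly onto a component of $\mathcal V$. Its {\bf puzzle pieces} of depth $j$ are the components of $\Phi^{-j}(\mathcal V)$, and its {\bf filled Julia set} is $K(\Phi)=\bigcap_j\Phi^{-j}(\mathcal V)$.

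\begin{theorem}[{\cite{KvS}; \cite[Theorem 6.1]{CDKvS}}]\label{thm:box}
Let $\Phi$ be a finite box mapping whose periodic points are all repelling. Suppose that no iterate of $\Phi$ has a polynomial-like restriction of degree at least two with connected filled Julia set. Then every point of $K(\Phi)$ lies in arbitrarily small puzzle pieces, and $K(\Phi)$ carries no invariant line field.
\end{theorem}

The statement in \cite{CDKvS} allows infinitely many components. For that reason it assumes that $\Phi$ is dynamically natural, and it has an exceptional Latt\`es case. Neither issue arises here. The components of $\mathcal U$ are finite in number and compactly contained in $\mathcal V$, and every puzzle piece contains an open set of escaping points. In particular, by the Koebe theorem, the points of $K(\Phi)$ whose orbits avoid a puzzle neighborhood of the critical points form a null set.

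\begin{theorem}[\cite{Ha}; see also \cite{LM}]\label{thm:conical}
Let $f$ be a rational map. Let $X$ be the set of points $x\in J_f$ for which there are $r>0$ and $N\ge1$ such that, for infinitely many $t$, the map $f^t$ has degree at most $N$ on the pullback through $x$ of the disk of radius $r$ around $f^t(x)$. If the support of an invariant line field meets $X$ in a set of positive area, then $f$ is a flexible Latt\`es map.
\end{theorem}

Every point of $J_f$ that is conical in the sense of Section \ref{sec:nice} belongs to $X$.

\begin{thebibliography}{CDKvS}

\bibitem[BD]{BD} L. Bartholdi and D. Dudko, \emph{Algorithmic aspects of branched coverings IV/V. Expanding maps}, Trans. Amer. Math. Soc. 370 (2018), 7679--7714.

\bibitem[BM]{BM} M. Bonk and D. Meyer, \emph{Expanding Thurston maps}, Math. Surveys Monogr. 225, Amer. Math. Soc., 2017.

\bibitem[CDKvS]{CDKvS} T. Clark, K. Drach, O. Kozlovski and S. van Strien, \emph{The dynamics of complex box mappings}, Arnold Math. J. 8 (2022), 319--410.

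\bibitem[CGZ]{CGZ} G. Cui, Y. Gao and J. Zeng, \emph{Invariant graphs in Julia sets and decompositions of rational maps}, arXiv:2408.12371.

\bibitem[DHS]{DHS} D. Dudko, M. Hlushchanka and D. Schleicher, \emph{A canonical decomposition of postcritically finite rational maps and their maximal expanding quotients}, arXiv:2209.02800.

\bibitem[DS]{DS} K. Drach and D. Schleicher, \emph{Rigidity of Newton dynamics}, Adv. Math. 408 (2022), 108591.

\bibitem[GGP]{GGP} N. Gao, Y. Gao and W. Peng, \emph{Rigidity of simple parabolic maps}, arXiv:2608.22328.

\bibitem[Ha]{Ha} P. Ha\"issinsky, \emph{Rigidity and expansion for rational maps}, J. London Math. Soc. (2) 63 (2001), 128--140.

\bibitem[HP]{HP} P. Ha\"issinsky and K. Pilgrim, \emph{Coarse expanding conformal dynamics}, Ast\'erisque 325 (2009).

\bibitem[Hu]{Hu} J. H. Hubbard, \emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in Topological methods in modern mathematics, Publish or Perish, 1993, 467--511.

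\bibitem[KL]{KL} J. Kahn and M. Lyubich, \emph{The quasi-additivity law in conformal geometry}, Ann. of Math. 169 (2009), 561--593.

\bibitem[KSS]{KSS} O. Kozlovski, W. Shen and S. van Strien, \emph{Rigidity for real polynomials}, Ann. of Math. 165 (2007), 749--841.

\bibitem[KvS]{KvS} O. Kozlovski and S. van Strien, \emph{Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials}, Proc. London Math. Soc. (3) 99 (2009), 275--296.

\bibitem[Le]{Le} G. Levin, \emph{On backward stability of holomorphic dynamical systems}, Fund. Math. 158 (1998), 97--107.

\bibitem[Li]{Li} W. R. Lim, \emph{Rigidity of J-rotational rational maps and critical quasicircle maps}, arXiv:2308.07217.

\bibitem[LM]{LM} M. Lyubich and Y. Minsky, \emph{Laminations in holomorphic dynamics}, J. Differential Geom. 47 (1997), 17--94.

\bibitem[Mi]{Mi} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton Univ. Press, 2006.

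\bibitem[Re]{Re} M. Rees, \emph{Persistent Markov partitions for rational maps}, arXiv:1306.6166.

\bibitem[RL]{RL} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems 27 (2007), 595--636.

\bibitem[RLS]{RLS} J. Rivera-Letelier and W. Shen, \emph{Statistical properties of one-dimensional maps under weak hyperbolicity assumptions}, arXiv:1004.0230.

\bibitem[RYZ]{RYZ} P. Roesch, Y. Yin and J. Zeng, \emph{Rigidity of non-renormalizable Newton maps}, Sci. China Math. 67 (2024), 855--872.

\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris S\'er. I Math. 298 (1984), 141--144.

\bibitem[Ze]{Ze} J. Zeng, \emph{Wandering exposed Julia components of rational maps}, arXiv:2610.31055.

\end{thebibliography}

\end{document}
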